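\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\title[Minimal $W^{s,n/s}$-energy in homotopy classes]{Minimal $W^{s,\frac ns}$-energy in homotopy classes: M\"obius maps and the Hopf invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\hE}{\widehat{\mathcal{E}}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\aleq}{\lesssim}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\sloppy

\begin{abstract}
We prove that in every dimension $n$ the M\"obius transformations, and no other maps, minimize the $W^{s,\frac ns}$-energy among maps $\Sp^n\to\Sp^n$ of nonzero degree, whenever $s\geq \frac{n}{2n+4}$. In degree one they stop being minimizers at a single threshold, which is larger than $\frac{n}{3n+6}$.
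For $n\geq 2$, every $s\in(0,1)$ and every closed target we show that the least $W^{s,\frac ns}$-energy of a homotopy class is comparable to its least $n$-energy. As an application, the Hopf invariant is estimated with the optimal exponent for all $s$.
\end{abstract}

\maketitle

\section{Introduction}
Let $s\in(0,1)$ and $p:=\frac ns$. The conformal fractional energy of a map $u$ from the sphere $\Sp^n\subset\R^{n+1}$ into a closed manifold $\Nn\subset\R^M$ is
\[
 \E_p(u):=\int_{\Sp^n}\int_{\Sp^n}\frac{|u(x)-u(y)|^p}{|x-y|^{2n}}\ d\sigma(x)\ d\sigma(y),
\]
where $\sigma$ is the surface measure of total mass one. This is the $p$-th power of the $W^{s,\frac ns}$-seminorm. Its first variation is the fractional $p$-Laplacian, and its critical points are the fractional $\frac ns$-harmonic maps of \cite{S15}.

The energy does not change when $u$ is precomposed with a M\"obius transformation, so bounded sequences may concentrate. Using a nonlinear commutator estimate, Schikorra \cite{S16} showed that sphere-valued critical points of bounded energy subconverge strongly off a finite set, and left the bubbles that form there to later work. Mazowiecka and Schikorra \cite{MS23,MSstab} then developed a Sacks--Uhlenbeck theory for the problem of minimizing in a homotopy class $\alpha$,
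\[
 \#_p\alpha:=\inf\{\E_p(u):\ u\in\alpha\}.
\]
There the infimum is attained unless it is just as cheap to split $\alpha$ into several bubbles. This leads to two questions about the numbers $\#_p\alpha$. Which nontrivial class is the cheapest, and what are its minimizers? And how fast does $\#_p\alpha$ grow with $\alpha$?

We consider the first question for $\Nn=\Sp^n$. Bourgain, Brezis and Mironescu \cite{BBM05} proved that $|\deg u|\leq C\,\E_p(u)$. For the local energy $\int|\nabla u|^n$ the minimizers are identified by a pointwise bound for the Jacobian, and for $n=1$, $p=2$ by Fourier series. Neither tool is available in general, and already on the circle the existence and the form of minimizers were posed as open problems, see \cite{Mi15,BM21,Br23}. After perturbative results near $p=2$ in \cite{Mi15,MSstab,MMS1}, Martino, Mazowiecka and Schikorra \cite{MMS2} recently proved that for $n=1$ and $1<p<4$ the minimizers of each degree are the Blaschke products. For $n\geq2$ we know of no exponent for which the minimizers had been identified. Our main result is
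\begin{theorem}\label{th:main}
Let $n\geq1$ and $n<p\leq 2n+4$. Every $u\in W^{\frac np,p}(\Sp^n,\Sp^n)$ with $\deg u\neq0$ satisfies
\[
 \E_p(u)\ \geq\ \E_p(\id)=2^{p-n-1}\,\frac{\Gamma(\frac{n+1}{2})\,\Gamma(\frac{p-n}{2})}{\sqrt\pi\ \Gamma(\frac p2)},
\]
with equality if and only if $u$ is a M\"obius transformation. If moreover $p\geq2$, then
\begin{equation}\label{eq:stab}
 \inf_{\Phi\text{ M\"obius}}\E_p(u-\Phi)\leq C(n,p)\,\big(\E_p(u)-\E_p(\id)\big).
\end{equation}
\end{theorem}
In particular the infimum in degree one is attained. The range of exponents is $s\geq\frac n{2n+4}$, which contains all $s\geq\frac12$ in every dimension. On the circle it extends the degree one case of \cite{MMS2} from $s>\frac14$ to $s\geq\frac16$. By \eqref{eq:stab}, minimizing sequences of degree one do not split into bubbles. The counterpart of this estimate for the local energy is due to Guerra, Lamy and Zemas \cite{GLZ}.

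We first treat the single exponent $p=2n+4$. After the map has been centered, as in Hersch's eigenvalue estimate \cite{He70}, this case reduces to an inequality between second moments. All smaller exponents then follow from an exact averaging formula. To state it we put
\[
 \hE_p(u):=\frac{\E_p(u)}{\E_p(\id)},\qquad
 \Phi_w(x):=\frac{(1-|w|^2)(x-w)}{|x-w|^2}-w ,
\]
where $w$ lies in the open unit ball $\B\subset\R^{n+1}$. Each $\Phi_w$ is a M\"obius transformation of $\Sp^n$.
\begin{lemma}\label{la:transfer}
Let $n<q<p$. There is a probability measure $\nu$ on $\B$, positive on every nonempty open set, such that for all measurable $u:\Sp^n\to\Sp^n$
\[
 \hE_q(u)=\int_{\B}\hE_p(\Phi_w\circ u)\ d\nu(w).
\]
\end{lemma}

Some upper bound on $p$ is necessary in Theorem~\ref{th:main}: on the circle the identity is not a minimizer for $p>8$, see \cite{MMS1}. Lemma~\ref{la:transfer} shows that the behavior changes exactly once. Let $\bar p_n$ be the larger root of
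\[
 p^2-3(n+2)\,p+8=0,
\]
so that $\bar p_1=8$ and $2n+4<\bar p_n<3n+6$.
\begin{theorem}\label{th:threshold}
For every $n\geq1$ and every degree $d$, the function $p\mapsto \#_p d/\E_p(\id)$ is nonincreasing on $(n,\infty)$. There is an exponent $p_*=p_*(n)$ with
\[
 2n+4\leq p_*\leq\bar p_n
\]
such that the M\"obius transformations of degree one minimize $\E_p$ in their class if and only if $p\leq p_*$. For $p<p_*$ they are the only minimizers.
\end{theorem}

We turn to the second question, now for an arbitrary target. For the local energy,
\[
 \#_\nabla\alpha:=\inf\Big\{\int_{\Sp^n}|\nabla v|^n:\ v\in\alpha\text{ Lipschitz}\Big\},
\]
lower bounds come from integral formulas for homotopy invariants. For example, the Hopf invariant of $v:\Sp^{4k-1}\to\Sp^{2k}$ satisfies
\begin{equation}\label{eq:riviere}
 |\deg_H v|\leq C\Big(\int_{\Sp^n}|\nabla v|^n\Big)^{1+\frac1n},\qquad n=4k-1,
\end{equation}
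by Whitehead's formula and the Sobolev inequality; see Rivi\`ere \cite{Ri98} for $k=1$. Van Schaftingen \cite{VS20} asked for a fractional version. Schikorra and Van Schaftingen \cite{SV20} proved one for $s\geq1-\frac1{4k}$, and Park and Schikorra \cite{PS23} treated other rational homotopy invariants for $s$ close to one. For small $s$ the decomposition theorem of \cite{VS20} applies, but its bounds are exponential in the energy. We show that the value of $s$ plays no role.
\begin{theorem}\label{th:compare}
Let $n\geq2$ and let $\Nn\subset\R^M$ be a smooth closed manifold. There are $\eps,C>0$, depending only on $n$ and $\Nn$, such that every continuous $u:\Sp^n\to\Nn$ is homotopic to a Lipschitz map $v$ with
\begin{equation}\label{eq:gap}
 \int_{\Sp^n}|\nabla v|^n\leq C\iint_{|u(x)-u(y)|>\eps}\frac{d\sigma(x)\ d\sigma(y)}{|x-y|^{2n}}.
\end{equation}
For every $p>n$ there is $C_p=C(n,p,\Nn)$ such that for all homotopy classes $\alpha$
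\begin{equation}\label{eq:compare}
 C_p^{-1}\ \#_\nabla\alpha\leq\#_p\alpha\leq C_p\ \#_\nabla\alpha.
\end{equation}
\end{theorem}
Thus every bound for a homotopy invariant in terms of the $n$-energy holds for all the energies $\E_p$ as well. From \eqref{eq:riviere} we obtain
\begin{corollary}\label{co:hopf}
Let $n=4k-1$ and $s\in(0,1)$. Every $u\in W^{s,\frac ns}(\Sp^n,\Sp^{2k})$ satisfies
\[
 |\deg_H u|\leq C(k,s)\ \E_{\frac ns}(u)^{1+\frac1n},
\]
and the exponent cannot be lowered.
\end{corollary}

Two problems remain open. We do not determine the exact value of $p_*(n)$. For $n\geq2$ we also do not decide whether the sharp bound $\E_p(u)\geq|\deg u|\,\E_p(\id)$ holds in higher degrees, as it does on the circle for $p<4$.

\section{Outline and Notation}
Section~\ref{s:top} treats the exponent $2n+4$, and Section~\ref{s:transfer} proves Lemma~\ref{la:transfer} by means of the heat flow on hyperbolic space. The two are combined in Section~\ref{s:main} to give Theorem~\ref{th:main}. Section~\ref{s:threshold} contains a second variation computation and the proof of Theorem~\ref{th:threshold}. Section~\ref{s:compare}, which is independent of the earlier ones, is devoted to Theorem~\ref{th:compare}. Two auxiliary lemmas are in the appendix.

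Integrals and $L^2$-norms on $\Sp^n$ are taken with respect to $\sigma$. Matrices carry the Hilbert--Schmidt norm. We write $A\aleq B$ for $A\leq CB$, where $C$ depends only on $n$, $p$ and $\Nn$.

M\"obius transformations may reverse orientation. If $|\Phi'|$ denotes the conformal factor of $\Phi$, then the Jacobian is $|\Phi'|^n$ and
\begin{equation}\label{eq:moeb}
 |\Phi(x)-\Phi(y)|^2=|\Phi'(x)|\,|\Phi'(y)|\,|x-y|^2.
\end{equation}
Hence $\E_p(f\circ\Phi)=\E_p(f)$ for every vector-valued $f$. The map $\Phi_w$ has degree one and inverse $\Phi_{-w}$, and $|\Phi_w'(x)|=(1-|w|^2)/|x-w|^2$. It extends to an isometry of the Poincar\'e ball $\B$ which sends $w$ to $0$.

We use two facts from Brezis and Nirenberg \cite{BN95}: smooth maps are dense in $W^{\frac np,p}(\Sp^n,\Nn)$, and all smooth maps sufficiently close to a given $u$ in this space are homotopic to each other. This defines the homotopy class of $u$, and shows that $\#_p\alpha$ can be computed with smooth maps. For $q<p$ and bounded $f$ we have $\E_p(f)\leq(2\|f\|_\infty)^{p-q}\E_q(f)$. So a map in $W^{\frac nq,q}(\Sp^n,\Nn)$ belongs to $W^{\frac np,p}(\Sp^n,\Nn)$, with the same homotopy class.

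\section{The exponent $p=2n+4$}\label{s:top}
The degree enters only through the following version of Hersch's centering argument.
\begin{lemma}\label{la:center}
Let $p>n$ and $u\in W^{\frac np,p}(\Sp^n,\Sp^n)$ with $\deg u\neq0$. Then $\int u\circ\Phi_{-a}=0$ for some $a\in\B$.
\end{lemma}
\begin{proof}
For $a\in\B$ and $f:\Sp^n\to\R^{n+1}$ put
\[
 b_f(a):=\int f\circ\Phi_{-a},\qquad \osc_a f:=\iint|f(\Phi_{-a}(x))-f(\Phi_{-a}(y))|.
\]
If $a\to\xi\in\Sp^n$, then $\Phi_{-a}(x)\to\xi$ for all $x\neq-\xi$. So for continuous $f$ the function $b_f$ extends continuously to $\overline\B$ with boundary values $f$, and $\osc_af\to0$ as $|a|\to1$. Moreover $|x-y|\leq2$, so H\"older's inequality and conformal invariance give
\[
 \osc_af\leq 4^{\frac np}\,\E_p(f)^{\frac1p}\qquad\text{for all }a\in\B.
\]

Let $u_j\to u$ in $W^{\frac np,p}$ be smooth sphere-valued maps of the same degree as $u$. Since the degree is not zero, $b_{u_j}$ vanishes at some $a_j\in\B$. Then
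\[
 \osc_{a_j}u_j\geq\int|u_j\circ\Phi_{-a_j}-b_{u_j}(a_j)|=1.
\]
Fix $i$ so large that $\osc_a(u_j-u_i)\leq\frac12$ for all $j\geq i$ and all $a$. Then $\osc_{a_j}u_i\geq\frac12$ for $j\geq i$, so the $a_j$ stay in a compact subset of $\B$. On such a set $b_{u_j}\to b_u$ uniformly. Any accumulation point of $(a_j)$ is therefore a zero of $b_u$.
\end{proof}

\begin{proposition}\label{pr:top}
Let $u:\Sp^n\to\Sp^n$ be measurable with $\int u=0$. There is an orthogonal matrix $R$ such that
\[
 \hE_{2n+4}(u)\geq1+c(n)\int|u(x)-Rx|^2\ d\sigma(x),
\]
where $c(n)>0$.
\end{proposition}
\begin{proof}
Set
\[
 A:=1-u(x)\cdot u(y)=\tfrac12|u(x)-u(y)|^2,\qquad B:=1-x\cdot y=\tfrac12|x-y|^2.
\]
The inequality between the arithmetic and geometric means gives $A^{n+1}B^{-n}+nB\geq(n+1)A$. We multiply by $A$ and integrate:
\begin{equation}\label{eq:amgm}
 \tfrac14\,\E_{2n+4}(u)=\iint\frac{A^{n+2}}{B^n}\geq(n+1)\iint A^2-n\iint AB.
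\end{equation}
Consider the matrices
\[
 S:=\int u\otimes u,\qquad L:=(n+1)\int u\otimes x.
\]
Since $\int u=\int x=0$,
\[
 \iint A^2=1+|S|^2,\qquad\iint AB=1+\frac{|L|^2}{(n+1)^2}.
\]
We have $\int x\otimes x=\frac1{n+1}I$, so $Lx$ is the $L^2$-projection of $u$ onto the linear maps. With $g:=u-Lx$ this gives
\begin{equation}\label{eq:bessel}
 S=\frac{LL^T}{n+1}+\int g\otimes g,\qquad 1=\operatorname{tr}S=\frac{|L|^2}{n+1}+\|g\|_{2}^2.
\end{equation}
The matrix $S_0:=S-\frac1{n+1}I$ is trace-free, so $|S|^2=\frac1{n+1}+|S_0|^2$. Inserting all this into \eqref{eq:amgm} we find
\begin{equation}\label{eq:deficit}
 \tfrac14\,\E_{2n+4}(u)\geq\frac{n+2}{n+1}+(n+1)|S_0|^2+\frac n{n+1}\|g\|_2^2.
\end{equation}
The constant on the right is $\iint B^2=\frac14\E_{2n+4}(\id)$.

Take a polar decomposition $L=(LL^T)^{\frac12}R$. As $|\lambda-1|\leq|\lambda^2-1|$ for $\lambda\geq0$, and $\|g\|_2\leq1$, we get from \eqref{eq:bessel}
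\[
 |L-R|\leq|LL^T-I|\leq(n+1)\big(|S_0|+\|g\|_2\big).
\]
Hence $\|u-Rx\|_2\aleq|S_0|+\|g\|_2$, and the claim follows from \eqref{eq:deficit}.
\end{proof}

\section{Changing the exponent: Proof of Lemma~\ref{la:transfer}}\label{s:transfer}
\begin{proof}
We shall find $\nu$ and a constant $c>0$ such that
\begin{equation}\label{eq:kernel}
 |b-b'|^q=c\int_\B|\Phi_w(b)-\Phi_w(b')|^p\ d\nu(w)\qquad\text{for all }b,b'\in\Sp^n.
\end{equation}
Then $\E_q(u)=c\int\E_p(\Phi_w\circ u)\,d\nu(w)$ by Tonelli's theorem. The choice $u=\id$ shows that $c=\E_q(\id)/\E_p(\id)$, which proves the lemma.

Give $\B$ the hyperbolic metric of curvature $-1$. Fix $b\neq b'$, let $\ell$ be the geodesic with these endpoints, and let $r(w)$ be the distance from $w$ to $\ell$. Then
\begin{equation}\label{eq:chord}
 |\Phi_w(b)-\Phi_w(b')|=\frac2{\cosh r(w)}.
\end{equation}
For $w=0$ this is the formula for the angle of parallelism. The general case follows because $\Phi_w$ is an isometry with $\Phi_w(w)=0$.

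On functions of $r$ the Laplace--Beltrami operator is
\[
 \Delta=\partial_r^2+\big(\tanh r+(n-1)\coth r\big)\,\partial_r,
\]
and the $L^1$-norm per unit length of $\ell$ is a constant multiple of
\[
 \|f\|:=\int_0^\infty|f(r)|\,\cosh r\ \sinh^{n-1}r\ dr.
\]
The heat semigroup $P_t=e^{t\Delta}$ commutes with isometries, so it maps bounded functions of $r$ to bounded functions of $r$. It does not increase $\|\cdot\|$, being a symmetric Markov semigroup on the quotient of $\B$ by a translation along $\ell$.

For $\tau>n$ put $f_\tau:=\cosh^{-\tau}r$ and $\lambda_\tau:=\tau(\tau-n)$. A direct computation gives
\[
 \Delta f_\tau=\lambda_\tau f_\tau-\tau^2f_{\tau+2},\qquad
 m_\tau:=\|f_\tau\|=\frac{\Gamma(\frac n2)\,\Gamma(\frac{\tau-n}2)}{2\,\Gamma(\frac\tau2)}.
\]
In particular $m_{\tau+2}=\frac{\tau-n}\tau m_\tau$, and the normalized functions $g_\tau:=f_\tau/m_\tau$ satisfy $(\lambda_\tau-\Delta)g_\tau=\lambda_\tau g_{\tau+2}$. They are smooth with bounded derivatives, so
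\begin{equation}\label{eq:resolvent}
 g_\tau=\mathcal R_\tau\,g_{\tau+2},\qquad
 \mathcal R_\tau:=\lambda_\tau(\lambda_\tau-\Delta)^{-1}=\int_0^\infty\lambda_\tau e^{-\lambda_\tau t}P_t\ dt.
\end{equation}

For $j\geq0$ let $\theta_j:=\lambda_{q+2j}/\lambda_{p+2j}\in(0,1)$. The resolvent identity can be written as
\[
 \mathcal R_{q+2j}=\mathcal Q_j\,\mathcal R_{p+2j},\qquad \mathcal Q_j:=\theta_jI+(1-\theta_j)\,\mathcal R_{q+2j}.
\]
All these operators commute. Iterating \eqref{eq:resolvent} for the exponents $q$ and $p$, we obtain for every $K\geq1$
\[
 g_q-\mathcal Q_0\cdots \mathcal Q_{K-1}\,g_p=\mathcal R_q\mathcal R_{q+2}\cdots\mathcal R_{q+2K-2}\,(g_{q+2K}-g_{p+2K}).
\]
Since $f_{p+2K}\leq f_{q+2K}$, it follows that
\begin{equation}\label{eq:L1}
 \|g_q-\mathcal Q_0\cdots \mathcal Q_{K-1}\,g_p\|\leq\|g_{q+2K}-g_{p+2K}\|\leq2\Big(1-\frac{m_{p+2K}}{m_{q+2K}}\Big).
\end{equation}
The right-hand side tends to zero as $K\to\infty$, because $\tau^{\frac n2}m_\tau$ has a positive limit.

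Let $\xi_0,\xi_1,\dots$ be independent random times, where $\xi_j=0$ with probability $\theta_j$, and otherwise $\xi_j$ is exponentially distributed with rate $\lambda_{q+2j}$. Then
\[
 \mathcal Q_0\cdots\mathcal Q_{K-1}=\mathbb E\,P_{\xi_0+\dots+\xi_{K-1}}.
\]
As $\sum_j\lambda_{q+2j}^{-1}<\infty$, the time $T:=\sum_j\xi_j$ is almost surely finite. So $\mathcal Q_0\cdots\mathcal Q_{K-1}g_p\to\mathbb E\,P_Tg_p$ pointwise, by dominated convergence. From \eqref{eq:L1} we conclude that $g_q=\mathbb E\,P_Tg_p$ almost everywhere, and then everywhere since both sides are continuous.

Define $\nu$ by $\int f\,d\nu:=\mathbb E\,(P_Tf)(0)$. This probability measure does not depend on $b$ and $b'$. It is positive on nonempty open sets, because $T>0$ with positive probability and the heat kernel is positive. By \eqref{eq:chord}, the identity $g_q(0)=\int g_p\,d\nu$ is \eqref{eq:kernel}.
\end{proof}

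\section{Minimality and stability: Proof of Theorem~\ref{th:main}}\label{s:main}
\begin{proof}
The value of $\E_p(\id)=\iint|x-y|^{p-2n}$ is a beta integral, and by conformal invariance every M\"obius transformation has this energy.

Put $p_0:=2n+4$ and $\delta:=\hE_p(u)-1$. If $p<p_0$, let $\nu$ be the measure of Lemma~\ref{la:transfer} for the exponents $p<p_0$. If $p=p_0$, let $\nu$ be the Dirac mass at $0$. In both cases
\begin{equation}\label{eq:avdef}
 \delta=\int_\B\big(\hE_{p_0}(\Phi_w\circ u)-1\big)\ d\nu(w).
\end{equation}
Each map $\Phi_w\circ u$ has nonzero degree. By Lemma~\ref{la:center} and Proposition~\ref{pr:top} there are a M\"obius transformation $\Psi_w$ and an orthogonal map $R_w$ with
\[
 \hE_{p_0}(\Phi_w\circ u)-1\geq c\,\|\Phi_w\circ u\circ\Psi_w-R_w\|_2^2.
\]
Thus the integrand in \eqref{eq:avdef} is nonnegative, and $\delta\geq0$.

Since $\nu(\{|w|\leq\frac12\})>0$, there is $w$ with $|w|\leq\frac12$ at which the integrand is at most $C\delta$. For this $w$ the map $\Theta:=\Phi_{-w}\circ R_w$ is bi-Lipschitz with a universal constant. Composing with $\Phi_{-w}$ on the left and with $\Theta^{-1}$ on the right, we find
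\begin{equation}\label{eq:L2close}
 \|u\circ\Psi-\id\|_2^2\aleq\delta,\qquad \Psi:=\Psi_w\circ\Theta^{-1}.
\end{equation}
If $\delta=0$, then $u=\Psi^{-1}$ is a M\"obius transformation.

Now let $p\geq2$ and $\phi:=u\circ\Psi-\id$. We integrate the elementary inequality
\[
 |\xi+\zeta|^p\geq|\xi|^p+p\,|\xi|^{p-2}\,\xi\cdot\zeta+c_p|\zeta|^p
\]
with $\xi=x-y$ and $\zeta=\phi(x)-\phi(y)$. The result is
\[
 \E_p(u)\geq\E_p(\id)+p\iint\frac{(x-y)\cdot(\phi(x)-\phi(y))}{|x-y|^{2n+2-p}}+c_p\,\E_p(\phi),
\]
where the double integral converges absolutely by H\"older's inequality. For every $\eta>0$, symmetry gives
\[
 \int_{|x-y|>\eta}\frac{x-y}{|x-y|^{2n+2-p}}\ d\sigma(y)=\frac x2\int_{|x-y|>\eta}|x-y|^{p-2n}\ d\sigma(y).
\]
Letting $\eta\to0$, we see that the double integral equals $\E_p(\id)\int x\cdot\phi$. Finally $x\cdot\phi=-\frac12|\phi|^2$, because $|x+\phi(x)|=1$. Therefore, by \eqref{eq:L2close},
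\[
 c_p\,\E_p(\phi)\leq\E_p(\id)\Big(\delta+\frac p2\|\phi\|_2^2\Big)\aleq\delta.
\]
As $\E_p(\phi)=\E_p(u-\Psi^{-1})$, this is \eqref{eq:stab}.
\end{proof}

\section{The threshold: Proof of Theorem~\ref{th:threshold}}\label{s:threshold}
The upper bound for $p_*$ comes from the second variation at the identity. For $n=1$ the following statement is contained in \cite{MMS1}.
\begin{proposition}\label{pr:unstable}
Let $p>\bar p_n$, and let $\phi$ be the tangential gradient of a nonzero spherical harmonic $Y$ of degree three. Then $u_\eps:=(x+\eps\phi)/|x+\eps\phi|$ satisfies $\E_p(u_\eps)<\E_p(\id)$ for small $\eps\neq0$.
\end{proposition}
\begin{proof}
Normalize $\|\phi\|_2=1$, so that $3(n+2)\|Y\|_2^2=1$. Put
\[
 \beta:=\frac p2-1,\qquad\gamma:=\beta-n>1,\qquad t:=x\cdot y,\qquad B:=1-t.
\]
We denote by $\kappa_j^\gamma$ the eigenvalue of the kernel $B^\gamma$ on spherical harmonics of degree $j$, see Lemma~\ref{la:funk}. We have
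\[
 1-u_\eps(x)\cdot u_\eps(y)=B-\eps\,a_1-\eps^2a_2+O(\eps^3)B,
\]
where
\[
 a_1=\phi(x)\cdot y+\phi(y)\cdot x,\qquad a_2=\phi(x)\cdot\phi(y)-\tfrac t2\big(|\phi(x)|^2+|\phi(y)|^2\big).
\]
The expansion is uniform, since $|u_\eps(x)-u_\eps(y)|^2/|x-y|^2$ and its derivatives in $\eps$ are bounded. The integral $\iint B^\gamma a_1$ vanishes, because $\int B^\gamma y\,d\sigma(y)$ is parallel to $x$. Hence
\[
 \E_p(u_\eps)=\E_p(\id)+2^{\frac p2-n}\,\frac p2\ J\,\eps^2+O(\eps^3),\qquad
 J:=\iint\Big(\frac\beta2B^{\gamma-1}a_1^2-B^\gamma a_2\Big).
\]
We split $J=J_1+J_2$, with
\begin{align*}
 J_1&:=\iint\big(\beta B^{\gamma-1}(\phi(x)\cdot y)^2+B^\gamma\,t\,|\phi(x)|^2\big),\\
 J_2&:=\iint\big(\beta B^{\gamma-1}(\phi(x)\cdot y)(\phi(y)\cdot x)-B^\gamma\phi(x)\cdot\phi(y)\big).
\end{align*}

By symmetry and an integration by parts in $y$,
\[
 \int B^{\gamma-1}(\phi(x)\cdot y)^2\,d\sigma(y)=\frac{|\phi(x)|^2}n\int B^{\gamma-1}(1-t^2)\,d\sigma(y)=-\frac{\kappa_1^\gamma}\gamma|\phi(x)|^2.
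\]
Consequently $J_1=(1-\frac\beta\gamma)\kappa_1^\gamma=\frac n\beta\kappa_0^\gamma$.

For $J_2$, we differentiate $B^{\gamma+1}$ in $x$ along $\phi(x)$ and in $y$ along $\phi(y)$, and integrate by parts twice. Since $\operatorname{div}\phi=-3(n+2)Y$, this yields
\[
 (\gamma+1)\iint\big(\gamma B^{\gamma-1}(\phi(x)\cdot y)(\phi(y)\cdot x)-B^\gamma\phi(x)\cdot\phi(y)\big)=3(n+2)\,\kappa_3^{\gamma+1}.
\]
Extend $Y$ to a homogeneous harmonic polynomial on $\R^{n+1}$, with gradient $DY$. Then $\phi=DY-3Yx$, and the components of $Yx-\frac1{n+5}DY$ are spherical harmonics of degree four. So $\phi$ is the sum of $\frac{n+2}{n+5}DY$, which has degree two, and a part of degree four. Since $\|DY\|_2^2=3(n+5)\|Y\|_2^2$, the squared norms of the two parts are $\frac{n+2}{n+5}$ and $\frac3{n+5}$. Altogether
\[
 J=\frac n\beta\,\kappa_0^\gamma+\frac{3(n+2)\beta}{\gamma(\gamma+1)}\,\kappa_3^{\gamma+1}+\frac n\gamma\cdot\frac{(n+2)\kappa_2^\gamma+3\kappa_4^\gamma}{n+5}.
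\]
We insert the values from Lemma~\ref{la:funk} and use
\[
 \frac{(n+2)(\beta+2)(\beta+3)+3(\gamma-2)(\gamma-3)}{n+5}=\beta(\beta-1)+3(n+2).
\]
With $\Pi_\beta:=\beta(\beta+1)(\beta+2)(\beta+3)$ we arrive at
\begin{align*}
 \frac{\Pi_\beta}{\kappa_0^\gamma}\,J&=n(\beta+1)(\beta+2)(\beta+3)\\
 &\quad+(\gamma-1)\big(n\beta(\beta-1)+3n(n+2)-3(n+2)\beta(2\beta-n)\big)\\
 &=-\tfrac12\,(n+3)\,(2\beta-n)\,\big(p^2-3(n+2)p+8\big).
\end{align*}
This is negative for $p>\bar p_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:threshold}]
Composition with $\Phi_w$ preserves the degree. So the monotonicity of $p\mapsto\#_pd/\E_p(\id)$ is immediate from Lemma~\ref{la:transfer}.

For $d=1$ this function is at most one. It equals one for $p\leq2n+4$ by Theorem~\ref{th:main}, and is less than one for $p>\bar p_n$ by Proposition~\ref{pr:unstable}. Let $p_*$ be the supremum of the exponents at which it equals one. For smooth $u$ the quantity $\hE_p(u)$ is continuous in $p$. Hence $\hE_{p_*}(u)\geq1$ for all smooth $u$ of degree one, and the function equals one at $p_*$ as well.

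It remains to prove uniqueness. Let $p<p_*$, $\deg u=1$ and $\hE_p(u)=1$. The function
\[
 F(w):=\hE_{p_*}(\Phi_w\circ u)
\]
satisfies $F\geq1$, and is continuous by \eqref{eq:moeb}. By Lemma~\ref{la:transfer} it has mean one with respect to a measure of full support, so $F\equiv1$. It follows that $\hE_{2n+4}(u)=1$: this is the value $F(0)$ if $p_*=2n+4$, and otherwise it is an average of $F$, again by Lemma~\ref{la:transfer}. By Theorem~\ref{th:main}, $u$ is a M\"obius transformation.
\end{proof}

\section{Comparison with the $n$-energy: Proof of Theorem~\ref{th:compare}}\label{s:compare}
As in \cite{BBM05,BBN05,VS20}, we extend $u$ by averaging, and count the places where the extension is far from $\Nn$. In \cite{VS20} these places are enclosed in hyperbolic balls, whose boundaries have exponentially large area. We pass below them along a Lipschitz graph instead. Apart from necks, on which the energy can be removed, this graph has linear area.

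\begin{proof}[Proof of Theorem~\ref{th:compare}]
Both sides of \eqref{eq:gap} are conformally invariant. By stereographic projection we may thus assume that $u:\R^n\to\Nn$ is continuous with a limit $u(\infty)$, and we put
\[
 G:=\iint_{|u(\xi)-u(\xi')|>\eps}\frac{d\xi\ d\xi'}{|\xi-\xi'|^{2n}}.
\]
Homotopies are required to be continuous on $\R^n\cup\{\infty\}$. Let $\Pi$ be the nearest point projection onto $\Nn$, which is smooth on a neighborhood of $\Nn$.

\emph{Step 1: the bad set.} Let $U(\cdot,y):=\eta_y*u$ for $y>0$, where $\eta_y$ is a standard mollifier supported in the ball of radius $y$. Put
\[
 O(x,y):=\frac1{|B_y|^2}\int_{B_y(x)}\int_{B_y(x)}|u(\xi)-u(\xi')|\ d\xi\ d\xi'.
\]
Then
\begin{equation}\label{eq:U}
 \dist(U(x,y),\Nn)+y\,|\nabla U(x,y)|\leq C(n)\,O(x,y).
\end{equation}
As $y\to0$ we have $U(\cdot,y)\to u$ and $O\to0$ uniformly. As $|x|+y\to\infty$ we have $U\to u(\infty)$ and $O\to0$. Let $\eps>0$ be small, depending only on $n$ and $\Nn$. The set $Z:=\{O\geq2\eps\}$ is a compact subset of the open upper half-space, and $\Pi\circ U$ is defined outside $Z$. If $Z$ is empty, then $\Pi\circ U$ is a homotopy from $u$ to a constant, and we are done.

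Otherwise choose a maximal family $(z_i,y_i)\in Z$, $i=1,\dots,m$, whose mutual hyperbolic distances are at least one. Let $B_i:=B_{y_i}(z_i)$. Since $\Nn$ is bounded and $O(z_i,y_i)\geq2\eps$,
\[
 1\aleq y_i^{-2n}\,\big|\{(\xi,\xi')\in B_i\times B_i:\ |u(\xi)-u(\xi')|>\eps\}\big|.
\]
If $\xi,\xi'\in B_i$, then $y_i\geq\frac12|\xi-\xi'|$. Given $\xi$, each dyadic range of $y_i$ contains at most $C(n)$ indices with $\xi\in B_i$. Therefore
\[
 \sum_iy_i^{-2n}\chi_{B_i\times B_i}(\xi,\xi')\aleq|\xi-\xi'|^{-2n},
\]
and summing over $i$ we obtain
\begin{equation}\label{eq:count}
 m\aleq G.
\end{equation}

\emph{Step 2: a graph below the bad set.} Identify $\R^n$ with $\R^n\times\{0\}$ and let
\[
 P:=\{(z_i,\pm y_i):\ 1\leq i\leq m\}\subset\R^{n+1},\qquad\rho(x):=\dist(x,P).
\]
A point $(x,y)\in Z$ is within hyperbolic distance one of some $(z_i,y_i)$, which implies $\rho(x)\leq e\,y<3y$. So the region $0<y\leq\frac13\rho(x)$ does not meet $Z$, and $u$ is homotopic to
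\[
 v_0(x):=\Pi\big(U(x,\tfrac13\rho(x))\big).
\]
Since $\rho$ is $1$-Lipschitz, \eqref{eq:U} gives $|\nabla v_0|\leq C(n)\,\eps/\rho$.

\emph{Step 3: making the necks radial.} Let $A_j\supset A_j'$ be the annuli of Lemma~\ref{la:annuli}, with centers $c_j$. On $A_j$ we have $\rho(x)\geq\frac12|x-c_j|$. As $n\geq2$, the oscillation of $v_0$ on each sphere $\{|x-c_j|=t\}\subset A_j$ is therefore at most $C(n)\,\eps$. Take a radial cutoff function $\chi_j$ which equals one on $A_j'$, vanishes outside $A_j$, and satisfies $|\nabla\chi_j|\aleq|x-c_j|^{-1}$. Define
\[
 v_1(x):=\Pi\Big((1-\chi_j(x))\,v_0(x)+\chi_j(x)\,v_0(c_j+|x-c_j|e_1)\Big)\quad\text{on }A_j,
\]
and $v_1:=v_0$ elsewhere. For small $\eps$ this map is well defined and homotopic to $v_0$. It is radial on each $A_j'$, and $|\nabla v_1|\aleq1/\rho$. By Lemma~\ref{la:annuli},
\begin{equation}\label{eq:offnecks}
 \int_{\R^n\setminus\bigcup_jA_j'}|\nabla v_1|^n\aleq m.
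\end{equation}

\emph{Step 4: removing the energy of the necks.} On the unbounded annulus $\{|x-c|\geq a\}$ among the $A_j'$ we have $v_1(x)=h(|x-c|)$, where $h$ is continuous on $[a,\infty]$. The maps $h(\min\{|x-c|,T\})$, with $T$ decreasing from $\infty$ to $a$, deform $v_1$ into a map that is constant there.

Next consider a bounded annulus $A_j'=\{a\leq|x-c|\leq b\}$ and let $\tau\in(0,1)$. Let $\psi$ be the radial homeomorphism about $c$ which is the identity for $|x-c|\geq b$, is the dilation by $1/\tau$ for $|x-c|\leq\tau a$, and is affine in $\log|x-c|$ in between. It is homotopic to the identity. Precomposition with $\psi$ leaves the $n$-energy inside and outside of the annulus unchanged. Because the map is radial on the annulus, the energy there is multiplied by
\[
 \left(\frac{\log(b/a)}{\log(b/(\tau a))}\right)^{n-1},
\]
which tends to zero with $\tau$. Each of the other annuli is connected, so it lies either inside or outside, and is only moved by a similarity. We may therefore treat the finitely many annuli one after the other, until their total energy is at most one.

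The resulting map $v$ is Lipschitz, constant near infinity and homotopic to $u$. By \eqref{eq:offnecks} and \eqref{eq:count},
\[
 \int_{\R^n}|\nabla v|^n\aleq m+1\aleq G.
\]
This proves \eqref{eq:gap}.

The double integral in \eqref{eq:gap} is at most $\eps^{-p}\E_p(u)$, which gives the first inequality in \eqref{eq:compare}. For the second one, let $v:\Sp^n\to\Nn$ be Lipschitz and let $g$ be the maximal function of $|\nabla v|$. Then
\[
 |v(x)-v(y)|\aleq\min\{1,|x-y|\,g(x)\}+\min\{1,|x-y|\,g(y)\}.
\]
Since $p>n$, we have $\int\min\{1,|x-y|\,g(x)\}^p\,|x-y|^{-2n}\,d\sigma(y)\aleq g(x)^n$. The maximal theorem now gives $\E_p(v)\aleq\int|\nabla v|^n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:hopf}]
The estimate follows from \eqref{eq:riviere} and \eqref{eq:compare}. For the optimality, fix a smooth map with nonzero Hopf invariant. Compose it with a self-map of $\Sp^{2k}$ of degree $L^{2k}$ and Lipschitz constant at most $CL$. The Hopf invariant is multiplied by $L^{4k}=L^{n+1}$, while the energy $\E_p$ of the composition is at most $CL^n$.
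\end{proof}

\appendix
\section{Useful Tools}
The eigenvalues used in Section~\ref{s:threshold} are given by the Funk--Hecke formula. They are computed for a range of exponents in \cite{FL12}, for example, and the formula extends to all $\gamma>-\frac n2$ by analyticity.
\begin{lemma}\label{la:funk}
For $\gamma>-\frac n2$, the integral operator on $\Sp^n$ with kernel $(1-x\cdot y)^\gamma$ acts on spherical harmonics of degree $j$ as multiplication by
\[
 \kappa_j^\gamma=\kappa_0^\gamma\prod_{i=0}^{j-1}\frac{i-\gamma}{n+\gamma+i},\qquad\kappa_0^\gamma>0.
\]
In particular $\kappa_0^{\gamma+1}=\kappa_0^\gamma-\kappa_1^\gamma=\frac{n+2\gamma}{n+\gamma}\,\kappa_0^\gamma$.
\end{lemma}

The last lemma says that, away from empty annuli, a finite set occupies only linearly many scales and locations. The counting argument uses the greedy ordering of Gonzalez \cite{Go85}, and is of the kind used for net-trees in computational geometry \cite{HM06}.
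\begin{lemma}\label{la:annuli}
Let $P\subset\R^{n+1}\setminus\R^n$ be a nonempty finite set which is symmetric under reflection in $\R^n$, and let $\rho(x):=\dist(x,P)$ for $x\in\R^n$. There are finitely many pairwise disjoint annuli
\[
 A_j=\{x\in\R^n:\ a_j<|x-c_j|<b_j\},\qquad0<8a_j\leq b_j\leq\infty,
\]
exactly one of them unbounded, such that $\frac12|x-c_j|\leq\rho(x)\leq\frac32|x-c_j|$ on $A_j$. Moreover, with $A_j':=\{2a_j\leq|x-c_j|\leq\frac12b_j\}$,
\[
 \int_{\R^n\setminus\bigcup_jA_j'}\rho^{-n}\ dx\leq C(n)\,\operatorname{card}P.
\]
\end{lemma}
\begin{proof}
For a nonempty symmetric subset $Q\subset P$ put $d_Q:=\diam Q>0$ and $D_Q:=\dist(Q,P\setminus Q)$, with $D_P:=\infty$. Call $Q$ a cluster if $D_Q\geq64\,d_Q$. Two clusters are nested or disjoint, for otherwise $D_Q\leq d_{Q'}$ and $D_{Q'}\leq d_Q$. Let $c_Q\in\R^n$ be the midpoint of a symmetric pair of points in $Q$. It is within distance $d_Q$ of every point in the convex hull of $Q$. Our annuli are
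\[
 A_Q:=\{2d_Q<|x-c_Q|<\tfrac14D_Q\},\qquad Q\text{ a cluster}.
\]
For $x\in A_Q$ we have
\[
 \tfrac12|x-c_Q|\leq\dist(x,Q)\leq\tfrac32|x-c_Q|<\tfrac38D_Q.
\]
So all points of $P$ nearest to $x$ lie in $Q$. This proves the bounds for $\rho$, and shows that disjoint clusters have disjoint annuli. If $Q'\subsetneq Q$, then $D_{Q'}\leq d_Q$, and $A_{Q'}$ is contained in $\{|x-c_Q|\leq\frac54d_Q\}$. Hence $A_{Q'}$ and $A_Q$ are disjoint in this case too.

Given $x\in\R^n$, write $\rho=\rho(x)$ and let $Q$ be the set of points of $P$ at distance less than $20\rho$ from $x$. Suppose that $d_Q<\frac1{20}\rho$. Then $D_Q\geq18\rho$, so $Q$ is a cluster. Also $\frac{19}{20}\rho\leq|x-c_Q|\leq\frac{21}{20}\rho$, so $x\in A_Q'$. Consequently, for every $x\notin\bigcup_Q A_Q'$ there are $\xi,\xi'\in P$ with
\begin{equation}\label{eq:active}
 |x-\xi|<20\rho(x),\qquad\tfrac1{20}\rho(x)\leq d:=|\xi-\xi'|\leq40\rho(x).
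\end{equation}

Order $P=\{\xi_1,\xi_2,\dots\}$ in such a way that each $\xi_k$ is a point farthest from $\{\xi_1,\dots,\xi_{k-1}\}$. Let $l_k$ be this distance, with $l_1:=\infty$. The $l_k$ are nonincreasing, and every point of $P$ is at distance less than $\frac d3$ from some $\xi_k$ with $l_k\geq\frac d3$. Choose such points for $\xi$ and for $\xi'$. They are distinct, and at most $\frac53d$ apart. The later one of the two, say $\xi_k$, therefore satisfies
\[
 k\geq2,\qquad\tfrac13d\leq l_k\leq2d,\qquad|\xi_k-\xi|\leq2d.
\]
Together with \eqref{eq:active} this gives $|x-\xi_k|\leq Cl_k$ and $\rho(x)\geq\frac1{80}l_k$. For each $k\geq2$, the integral of $\rho^{-n}$ over the set of $x$ with these two properties is at most $C(n)$. Summing over $k$ completes the proof.
\end{proof}

\end{document}
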